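\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
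\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Joint Laws of Longest Monotone Subsequences]{Exact Formulae Relating to Joint Laws of Longest Monotone Subsequences and to the Airy Sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the joint distribution of the lengths of longest monotone subsequences in any number of overlapping windows of a random permutation or (fixed-point free) involution. We express it by integrals over products of classical groups, which reduce to those of Gessel and Rains for a single window, and we transform the Poissonized distribution into a series of contour integrals. For permutations the scaling limit of these lengths is the Airy sheet, for which, as far as we know, not even the general two-point distribution has been available. We obtain the complete joint law of the four values of the Airy sheet at the corners of a rectangle in terms of one Fredholm determinant with an elementary kernel. This yields all two-point distributions, and the probability that two given geodesics of the directed landscape are disjoint. The limit formula extends to grids with up to four cells, on the cone cut out by the quadrangle inequalities, and is the leading term of a complete asymptotic expansion.
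\end{abstract}

\maketitle

\section{Introduction}

A \emph{window} of a permutation $\sigma\in S_n$ is a stretch of consecutive entries of the sequence $\sigma_1,\ldots,\sigma_n$. We denote by $L_I(\sigma)$ the length of longest increasing subsequences within the window~$I$. If $\sigma$ is drawn uniformly from $S_n$, or from its (fixed-point free) involutions, the $L_I$ are dependent random variables. The present paper studies their joint distribution, both exactly and as $n$ grows large.

\subsection*{Group Integrals}
For a single length $L$, Gessel \cite{Gessel} and Rains \cite{Rains} found that
\begin{equation}\label{eq:rains}
\big|\{\sigma\in S_n : L(\sigma)\le l\}\big| = \E_{U\in U(l)}\,|\tr U|^{2n}.
\end{equation}
For involutions the unitary group is replaced by an orthogonal or a symplectic one \cite{BR1,Rains}. These formulae underlie the Tracy--Widom limit laws of Baik, Deift and Johansson \cite{BDJ} and of Baik and Rains \cite{BR2}. They also underlie the work of Bornemann \cite{Bor1,Bor2}, who expanded the Poissonized distributions to all orders and who expects such expansions to have a bearing on growth models of the KPZ class. To reach the full scaling limit of those models one needs joint laws, and hence a replacement for \eqref{eq:rains}.

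We give such a replacement in Sect.~\ref{sect:gen}. Each window $I$ with bound $l_I$ contributes a group $U(l_I)$, and neighboring windows are coupled by characteristic polynomials. The formula holds for any number of windows. It covers the three involution cases of \cite{Bor2} as well, where only the group attached to the largest window changes (Cor.~\ref{cor:count}).

\subsection*{The Airy Sheet}
Take a Poisson process of unit intensity in the plane and let $L^\epsilon(x,y)$ be the length of longest increasing chains of its points in the rectangle
\begin{equation}\label{eq:rect}
\big[2x\epsilon^{-2},\,\epsilon^{-3}+2y\epsilon^{-2}\big]\times\big[0,\epsilon^{-3}\big].
\end{equation}
These are Poissonized windows with about $\epsilon^{-6}$ entries. By a theorem of Dauvergne and Vir\'ag \cite[Thm.~1.7]{DV}, as $\epsilon\to0^+$,
\begin{equation}\label{eq:DV}
\epsilon\big(L^\epsilon(x,y)-2\epsilon^{-3}-2(y-x)\epsilon^{-2}\big)\to \cS(x,y)
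\end{equation}
in distribution with respect to locally uniform convergence. The continuous random function $\cS$ is the \emph{Airy sheet}. It was predicted in \cite{CQR} and constructed in \cite{DOV}, and the directed landscape is built from independent copies of it.

The construction does not provide the finite-dimensional distributions of $\cS$. Formulae are known in two situations. First, for \emph{nested} windows the problem reduces to the Airy process of Pr\"ahofer and Spohn \cite{PS}, by the shift invariance of \cite{BGW,Dau}. Second, the KPZ fixed point of Matetski, Quastel and Remenik \cite{MQR} gives the probability that $\cS(x,y)\le f(x)+g(y)$ for all $x,y$. To see what is missing, fix $x_1<x_2$ and $y_1<y_2$, write $\cS_{ij}=\cS(x_i,y_j)$, and consider
\begin{equation}\label{eq:F}
F(a,b,c,d):=\prob\big(\cS_{11}\le a,\ \cS_{22}\le b,\ \cS_{12}\le c,\ \cS_{21}\le d\big).
\end{equation}
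As is pointed out in \cite{MQR}, the KPZ fixed point gives $F$ on the hyperplane $c+d=a+b$ only, which does not determine the law. In particular, it does not give the limit law of two overlapping windows, that is, of $(\cS_{11},\cS_{22})$. The multi-time formulae of \cite{JR,Liu} concern a single initial condition. Exact formulae for colored models \cite{BK,GMW} do involve several initial conditions, but we are not aware of a passage from them to \eqref{eq:F}.

\subsection*{The Limit Law}
We prove in Thm.~\ref{thm:det} that, on the whole half-space $c+d\le a+b$,
\begin{equation}\label{eq:main}
F(a,b,c,d)=\Phi(a,b,c,d),\qquad \Phi^2=\det(1+AB).
\end{equation}
Here $\Phi$ is an entire function, and $A$, $B$ are integral operators on eight vertical lines in $\C$. The lines carry the cubic exponential weights of the Airy function, and each block of the kernels is either $0$ or $1/(u-v)$. The half-space contains the support of the law, and \eqref{eq:main} determines $F$ on all of $\R^4$ by a single integration (Thm.~\ref{thm:full}). In particular,
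\begin{equation}\label{eq:twopoint}
\prob\big(\cS(x_1,y_1)\le a,\ \cS(x_2,y_2)\le b\big)=\int_{-\infty}^\infty \Phi_c(a,b,c,a+b-c)\,dc,
\end{equation}
where $\Phi_c$ is the partial derivative in the third argument. We also get the exact probability that two geodesics of the directed landscape are disjoint (Cor.~\ref{cor:disjoint}).

More generally, $\Phi$ is given by an explicit series for any $p\times q$ grid with $(p-1)(q-1)\le4$, which includes the sizes $3\times3$ and $2\times5$. For these grids the Poissonized distribution has an asymptotic expansion in powers of $\epsilon$ to all orders (Thm.~\ref{thm:expan}).

Let us state the limits of these results. For larger grids our finite-size formulae remain exact, but we do not know whether the limiting series converges. For involutions we give the exact formulae only. The hypotheses formulated in \cite{Bor1,Bor2} are neither used nor settled here.

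\subsection*{Organization of the paper}
In Sect.~\ref{sect:gen} we prove the group integrals. In Sect.~\ref{sect:poisson} we Poissonize them and transform them into a series of contour integrals, which is expanded in Sect.~\ref{sect:expan}. In Sect.~\ref{sect:sheet} we derive the formulae for the Airy sheet. The estimate that controls the series, and that causes the restriction on the grid, is proved in Appendix~\ref{app:bound}.

\section{The Generating Functions}\label{sect:gen}

\subsection{Windows and admissible bounds}\label{sect:windows}
We cut the words $w=w_1\cdots w_n$ of positive integers into $m$ consecutive blocks of sizes $n_1,\ldots,n_m\ge0$. The window $[i,j]$ consists of the blocks $i,\ldots,j$, and $L_{[i,j]}(w)$ is the maximal length of its \emph{strictly} increasing subsequences. We fix sets $\mathfrak A,\mathfrak B\subset\{1,\ldots,m\}$ with $1\in\mathfrak A$, $m\in\mathfrak B$, and consider the family
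\[
\cP:=\big\{[i,j] : i\in\mathfrak A,\ j\in\mathfrak B,\ i\le j\big\},
\]
ordered by inclusion. Its largest element is $T:=[1,m]$, and $I(i)$ denotes its smallest element containing block $i$. For $I=[i,j]\in\cP$ we obtain $I^-$ by replacing $i$ with its predecessor in $\mathfrak A$, $I^+$ by replacing $j$ with its successor in $\mathfrak B$, and $I^*$ by doing both. Terms, factors and conditions that involve a non-existent window are omitted.

\begin{definition}
Non-negative integers $(l_I)_{I\in\cP}$ are \emph{admissible} if, for all $I\in\cP$,
\begin{equation}\label{eq:adm}
l_I\le l_{I^-},\qquad l_I\le l_{I^+},\qquad l_I+l_{I^*}\le l_{I^-}+l_{I^+}.
\end{equation}
\end{definition}

The lengths $(L_I(\sigma))_I$ of a permutation are themselves admissible.\footnote{The third condition is the familiar quadrangle inequality. Draw increasing curves through longest subsequences of $I$ and of $I^*$, each from the lower left to the upper right corner of its window. The curves meet, and exchanging their upper parts gives subsequences of $I^-$ and of $I^+$.} Therefore the probabilities $\prob(L_I\le l_I \text{ for all } I\in\cP)$ with admissible bounds determine the joint law, by M\"obius inversion in the set of admissible arrays.

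\subsection{Group integrals}
Fix admissible bounds, and radii with $\varrho_T=1$ and $\varrho_I>\varrho_J$ for $I\subsetneq J$. For $I\ne T$ let the $U_I$ be independent, with $\varrho_I^{-1}U_I$ Haar distributed in $U(l_I)$. We put
\[
\cK:=\prod_{I\in\cP}\frac{\det(1-U_{I^*}\otimes U_I^{-1})}{\det(1-U_{I^-}\otimes U_I^{-1})\,\det(1-U_{I^+}\otimes U_I^{-1})}
\]
and define, keeping $U_T=U\in U(l_T)$ fixed,
\begin{equation}\label{eq:Psi}
\Psi(U):=\E\Big(\cK\cdot\prod_{i=1}^m\big(\tr U_{I(i)}\big)^{n_i}\Big).
\end{equation}

\begin{theorem}\label{thm:words}
Let the bounds be admissible, let $k=l_T$, and let $\xi_1,\ldots,\xi_k$ be the eigenvalues of $U$. Then
\begin{equation}\label{eq:words}
\Psi(U)=\sum_w \xi_{w_1}\cdots\,\xi_{w_n},
\end{equation}
where the sum is over all $w\in\{1,\ldots,k\}^n$ with $L_I(w)\le l_I$ for all $I\in\cP$.
\end{theorem}

\begin{corollary}\label{cor:count}
Let the bounds be admissible and $l=l_T$. The number of $\sigma\in S_n$ with $L_I(\sigma)\le l_I$ for all $I\in\cP$ is
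\begin{subequations}
\begin{align}
&\E_{U\in U(l)}\,(\tr U^{-1})^n\,\Psi(U) &&\text{among all permutations,}\label{eq:perm}\\
&\E_{U\in O(l)}\det(1+U)\,\Psi(U) &&\text{among the involutions,}\\
&\E_{U\in O(l)}\,\Psi(U) &&\text{among the fixed-point free involutions.}
\end{align}
\end{subequations}
For even $l$, the number of fixed-point free involutions whose longest decreasing subsequences obey the bounds is $\E_{U\in \mathrm{Sp}(l)}\,\Psi(U)$.
\end{corollary}

For $m=1$ we have $\Psi(U)=(\tr U)^n$ and recover \eqref{eq:rains} and its analogues for involutions.

\begin{example}
Take block sizes $2,1,2$ and the windows $[2,2]$, $[1,2]$, $[2,3]$, $[1,3]$ with bounds $1,2,2,3$. In terms of complete symmetric polynomials, \eqref{eq:Psi} evaluates to
\[
\Psi=3h_1h_2^2+h_1^2h_3-2h_2h_3-2h_1h_4+h_5,
\]
so that \eqref{eq:perm} gives $90+20-20-10+1=81$. Indeed, $120-2\cdot20+1=81$ permutations in $S_5$ have neither their first three nor their last three entries increasing.
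\end{example}

\begin{remark}
Bounds on increasing subsequences correspond to rank conditions on matrices by Gr\"obner degeneration \cite{KM,Sturmfels}, and windows correspond to the interval rank varieties of Knutson \cite{Knutson}. Formula \eqref{eq:nested} below has the shape of a fixed-point formula on a Bott--Samelson resolution. This background suggested Thm.~\ref{thm:words}, but the proof does not use it.
\end{remark}

The proof of Thm.~\ref{thm:words} takes three steps and is completed in Sect.~\ref{sect:residues}.

\subsection{Symmetrization}
For a set $\cW$ of words in the letters $1,\ldots,k$ we write $\cG(\cW)$ for the sum of their monomials $\xi_{w_1}\xi_{w_2}\cdots$. For a \emph{level} $0\le p\le k$, let $L^p_{ij}(w)$ be the maximal length of the strictly increasing subsequences of $[i,j]$ that use letters $\le p$ only. As a function of $p$ it has increments in $\{0,1\}$.

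Fix $1\le p<k$. Read the letters $p$ of a word as opening and the letters $p+1$ as closing brackets, and match them. The unmatched ones form a subword $(p+1)^ap^b$. The \emph{$p$-string} of the word is obtained by varying $a$ and $b$ while $a+b$ is fixed, and the member with $b=0$ is its \emph{head}. The matched pairs are the same throughout a string.

All lengths $L^{p'}_{ij}$ of level $p'\ne p$ are constant on $p$-strings. To see this, note that the positions of the brackets are fixed. Moreover, an interval of positions contains a $p$ before a $p+1$ if and only if it contains a matched pair. So, in every interval of positions, the maximal length of strictly increasing subsequences in the letters $p,p+1$ is constant, and the other letters do not change.

The generating function of a $p$-string is symmetric in $\xi_p,\xi_{p+1}$. Hence so is $\cG(\cW)$ whenever $\cW$ is defined by conditions on lengths of levels other than $p$. The next lemma rests on the string property that is familiar from Demazure crystals \cite{Kashiwara}.

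\begin{lemma}\label{lem:sym}
Consider the words made of the first $j$ blocks, subject to some fixed conditions on lengths of level $k$. Let $\kappa_1,\ldots,\kappa_j:\{0,\ldots,k\}\to\N_0$ have increments in $\{0,1\}$, and let $\cW$ be the set of those words for which
\begin{equation}\label{eq:kappa}
L^p_{ij}\le\kappa_i(p)\qquad(1\le i\le j,\ 0\le p\le k).
\end{equation}
Given $0\le\alpha\le\beta\le k$, let $\cW'$ be obtained by dropping the conditions with $\alpha<p<\beta$. Then
\begin{equation}\label{eq:sym}
\cG(\cW')=\sum_\pi\pi\bigg(\frac{\cG(\cW)}{\prod_{\alpha<p<q\le\beta}(1-\xi_p/\xi_q)}\bigg),
\end{equation}
where $\pi$ runs through the permutations of the variables $\xi_{\alpha+1},\ldots,\xi_\beta$.
\end{lemma}

\begin{proof}
First let $\alpha=p-1$ and $\beta=p+1$, and denote the operator in \eqref{eq:sym} by $D_p$. It is linear over the polynomials symmetric in $\xi_p,\xi_{p+1}$, and it maps $\xi_{p+1}^c$ to $\sum_{a+b=c}\xi_{p+1}^a\xi_p^b$. So it maps the generating function of a $p$-string, and also that of its head, to the generating function of the string. Since $\cW'$ is a union of $p$-strings, it suffices to show that each single condition $L^p_{ij}\le\kappa_i(p)$ selects from such a string either all of it or just its head.

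The condition follows from those of levels $p\pm1$ unless $\kappa_i(p-1)=\kappa_i(p)=\kappa_i(p+1)-1$. In that case consider the shortest initial part of the window $[i,j]$ that contains a strictly increasing subsequence of length $\kappa_i(p)$ in letters $<p$. If there is no such part, the condition holds on the whole string. Otherwise it says that no letter $p$ comes after this part. No matched $p$ comes after it, by the condition of level $p+1$. So the head satisfies the condition. Any other member satisfies it if and only if the last unmatched position does not come after this part, which is the same statement for all of them.

Dropping the conditions of level $p$ is the same as raising each $\kappa_i(p)$ to $\min(\kappa_i(p-1)+1,\kappa_i(p+1))$, that is, as sorting two adjacent increments of $\kappa_i$ into decreasing order. For general $\alpha,\beta$, the operator in \eqref{eq:sym} is the product of the $D_p$ along any reduced word of the longest permutation of $\alpha+1,\ldots,\beta$ (see \cite[Chap.~II]{Macdonald}). Taking the word of bubble sort, all increments between $\alpha$ and $\beta$ get sorted. Then $\kappa_i(p)=\min(\kappa_i(\alpha)+p-\alpha,\kappa_i(\beta))$ for $\alpha<p<\beta$, and the corresponding conditions are redundant.
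\end{proof}

\subsection{A sum over nested sets}
We identify finite sets of non-zero numbers (or variables) with formal sums of their elements. We write $\bar V$ for the set of reciprocals of $V$, multiply formal sums distributively, and put $\Omega\big[\sum c_z z\big]:=\prod(1-z)^{-c_z}$ for integers $c_z$.

\begin{lemma}\label{lem:nested}
The right-hand side of \eqref{eq:words} equals
\begin{equation}\label{eq:nested}
\sum_{(V_I)}\ \prod_{i=1}^m\Big(\sum_{\xi\in V_{I(i)}}\xi\Big)^{n_i}\prod_{I\ne T}\Omega\big[(V_{I^-}+V_{I^+}-V_{I^*}-V_I)\bar V_I\big],
\end{equation}
summed over all families of sets $V_I\subset\Xi:=\{\xi_1,\ldots,\xi_k\}$, $I\in\cP$, with $|V_I|=l_I$ and $V_I\subset V_J$ for $I\subset J$.
\end{lemma}

\begin{proof}
For $1\le i\le j\le m$ let $r_{ij}$ be the bound of the smallest window of $\cP$ containing $[i,j]$. The conditions on $w$ are equivalent to $L^k_{ij}\le r_{ij}$ for all $i\le j$. We put $r_{j+1,j}:=0$ and $r_{i,m+1}:=k$. By \eqref{eq:adm}, $r_{ij}$ increases with the window and
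\begin{equation}\label{eq:submod}
r_{i,j+1}-r_{h,j+1}\le r_{ij}-r_{hj}\qquad(i\le h\le j\le m).
\end{equation}
For $1\le h\le j+1$ let $\cW_{h,j}$ be the set of words made of $j$ blocks such that $L^k_{ij'}\le r_{ij'}$ for all $i\le j'<j$ and
\begin{align*}
&L_{ij}^{k-r_{i,j+1}}=0\quad\text{and}\quad L_{ij}^{k-r_{hj}}\le r_{ij}-r_{hj} &&(1\le i<h),\\
&L_{ij}^{k-r_{ij}}=0 &&(h\le i\le j).
\end{align*}
We have to compute $\cG(\cW_{m+1,m})$. Write $V_{ij}:=\{\xi_p:p>k-r_{ij}\}$. Looking at the levels that occur in its definition, we see that $\cG(\cW_{h,j})$ is invariant under the permutations of $\Xi$ that preserve the flag
\[
V_{1,j+1}\supset\cdots\supset V_{h-1,j+1}\supset V_{hj}\supset\cdots\supset V_{jj}.
\]
So we can evaluate it at any flag of subsets of $\Xi$ with these cardinalities. A word of $\cW_{1,j}$ is a word of $\cW_{j,j-1}$ followed by an arbitrary block of letters $>k-r_{jj}$. Hence
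\begin{equation}\label{eq:rec1}
\cG(\cW_{1,j})=\Big(\sum_{\xi\in V_{jj}}\xi\Big)^{n_j}\cG(\cW_{j,j-1}),\qquad \cG(\cW_{1,0})=1.
\end{equation}

Next let $h\le j$ and put
\[
\alpha:=k-r_{h,j+1}\ \le\ \gamma:=k-r_{hj}\ \le\ \beta:=k-r_{h+1,j}.
\]
The set $\cW_{h,j}$ is of the form \eqref{eq:kappa} with
\[
\kappa_i(p)=\begin{cases}
\min\big((p-k+r_{i,j+1})_+,\ r_{ij}-r_{hj}+(p-\gamma)_+\big), & i\le h,\\
(p-k+r_{ij})_+, & i>h.
\end{cases}
\]
We claim that dropping the levels $\alpha<p<\beta$ gives $\cW_{h+1,j}$. For $i>h$ nothing changes, since $k-r_{ij}\ge\beta$. Let $i\le h$. For $p\le\alpha$ the minimum is attained by its first term, by \eqref{eq:submod}, so these levels just say that $L_{ij}^{k-r_{i,j+1}}=0$. Given that, the levels $p\ge\beta$ just say that $L^\beta_{ij}\le r_{ij}-r_{h+1,j}$. This proves the claim.

Now $\cG(\cW_{h,j})$ is symmetric in $\xi_{\alpha+1},\ldots,\xi_\gamma$ and in $\xi_{\gamma+1},\ldots,\xi_\beta$. As the symmetrizer \eqref{eq:sym} of either group of variables maps $1$ to $1$, Lemma~\ref{lem:sym} gives
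\begin{equation}\label{eq:rec2}
\cG(\cW_{h+1,j})=\sum_{V_{hj}}\cG(\cW_{h,j})\cdot\Omega\big[(V_{h,j+1}-V_{hj})(\bar V_{hj}-\bar V_{h+1,j})\big],
\end{equation}
where $V_{hj}$ runs through all sets of size $r_{hj}$ between $V_{h+1,j}$ and $V_{h,j+1}$.

Iterating \eqref{eq:rec1} and \eqref{eq:rec2} yields a sum over all nested families $(V_{ij})$ with $|V_{ij}|=r_{ij}$. After a summation by parts in $h$, the arguments of $\Omega$ add up to
\[
\sum_{i\le j\le m}\big(V_{i,j+1}+V_{i-1,j}-V_{i-1,j+1}-V_{ij}\big)\bar V_{ij},
\]
where $V_{i,m+1}=\Xi$ and terms with first index $0$ are omitted. For reasons of cardinality, $V_{ij}=V_I$ for the smallest $I\in\cP$ containing $[i,j]$. So the bracket vanishes if $i\notin\mathfrak A$ or $j\notin\mathfrak B$, and also if $[i,j]=T$. In the remaining cases it is the one in \eqref{eq:nested}.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:words}}\label{sect:residues}
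Let $f$ be a symmetric function of $r$ variables that is analytic near the closed polydisc of radius $\varrho$. Let $Y,Z$ be disjoint finite subsets of $\{0<|z|<\varrho\}$ with $|Y|-|Z|\ge r$. Identifying a matrix with its eigenvalues, we have
\begin{equation}\label{eq:res}
\E_{U\in\varrho\, U(r)}\,f(U)\,\Omega\big[(Y-Z)\bar U\big]=\sum_{V\subset Y,\ |V|=r}f(V)\,\Omega\big[(Y-Z-V)\bar V\big].
\end{equation}
Indeed, the Weyl measure $\frac1{r!}\prod_{a\ne b}(1-u_a/u_b)\prod_a du_a/(2\pi\ii u_a)$ has a pole of order $r$ at $u_a=0$, where $\Omega[(Y-Z)\bar U]$ vanishes to order $|Y|-|Z|$. So only the simple poles in $Y$ contribute. The Vandermonde factor forces them to be distinct, and the residues are the terms on the right.

By continuity we may assume the $\xi_p$ to be distinct. We carry out the integrations in \eqref{eq:Psi}, larger windows first. When we come to $U_I$, the matrices of all larger windows have been replaced by nested subsets of $\Xi$. The factor of $\cK$ with index $I$ is then $\Omega[(Y-Z)\bar U_I]$, where
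\[
Y=V_{I^-}\cap V_{I^+},\qquad Z=V_{I^*}\setminus(V_{I^-}\cup V_{I^+}).
\]
(If only one of $I^-,I^+$ exists, $Y$ is its set and $Z=\emptyset$.) By \eqref{eq:adm} we have $|Y|-|Z|\ge l_I$. All other factors are analytic in the eigenvalues of $U_I$ near the closed polydisc of radius $\varrho_I$, because smaller windows have larger radii. So \eqref{eq:res} applies at each step, and the result is \eqref{eq:nested}.\qed

\subsection{Proof of Cor.~\ref{cor:count}}
The polynomial \eqref{eq:words} is symmetric. Reversing the alphabet, we see that it also enumerates the words whose strictly decreasing subsequences obey the bounds. Under the Robinson--Schensted correspondence, the shape of a window is that of the rectification of the corresponding part of the recording tableau \cite[\S5.1]{Fulton}. The number of its rows is the length of longest strictly decreasing subsequences. Let $\mathcal Q$ be the set of standard tableaux for which these numbers of rows obey the bounds. Then
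\[
\Psi=\sum_{Q\in\mathcal Q}s_{\lambda(Q)},
\]
where $s_{\lambda(Q)}$ is the Schur polynomial of the shape of $Q$, which has at most $l$ rows. A permutation obeys the bounds for decreasing subsequences if and only if its recording tableau is in $\mathcal Q$. It obeys them for increasing subsequences if and only if the transposed tableau is in $\mathcal Q$.

Each standard tableau of shape $\lambda$ records $d_\lambda$ permutations, $d_\lambda$ being the number of such tableaux. Exactly one of them is an involution, which is fixed-point free if and only if all columns of $\lambda$ are even. It remains to recall (see \cite{BR1,Rains}) that $\E_{U(l)}(\tr U^{-1})^ns_\lambda=d_\lambda$, that $\E_{O(l)}s_\lambda$ is the indicator of all rows being even, and that $\E_{\mathrm{Sp}(l)}s_\lambda$ is the indicator of all columns being even. Finally $\E_{O(l)}\det(1+U)s_\lambda=1$ by Pieri's rule, since exactly one vertical strip makes all rows even.\qed

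\section{The Poissonized Distributions}\label{sect:poisson}

Now let the blocks be adjacent rectangles of widths $t_1,\ldots,t_m$ and common height $s$, filled with a Poisson process of unit intensity. We write $t_I$ for the width of the window $I$. Given the numbers $n_i$ of points in the blocks, the points form a uniform permutation. Summing \eqref{eq:perm} against the Poisson weights gives
\begin{equation}\label{eq:poisson}
\prob(L_I\le l_I \text{ for all } I\in\cP)=e^{-st_T}\,\E\Big(\cK\cdot\exp\Big(s\tr U_T^{-1}+\sum_{i=1}^m t_i\tr U_{I(i)}\Big)\Big),
\end{equation}
where $U_T$ is Haar distributed too. (As $\Psi$ is homogeneous of degree $n$, the other powers of $\tr U_T^{-1}$ do not contribute.)

The dimensions in \eqref{eq:poisson} grow with the bounds, so we transform it further. For $\nu\in\N_0^{\cP}$ we attach to each window the variables $u_{I,a}$, $v_{I,a}$, $a=1,\ldots,\nu_I$, and put
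\[
C_I:=\det\Big(\frac1{u_{I,a}-v_{I,b}}\Big)_{a,b=1}^{\nu_I},\qquad
X_{IJ}:=\prod_{a=1}^{\nu_I}\prod_{b=1}^{\nu_J}\frac{(u_{I,a}-u_{J,b})(v_{I,a}-v_{J,b})}{(u_{I,a}-v_{J,b})(v_{I,a}-u_{J,b})}.
\]
With $|\nu|=\sum\nu_I$ and $\nu!=\prod\nu_I!$ as usual, we define
\begin{equation}\label{eq:R}
R_\nu(u,v):=\prod_{I}C_I^2\prod_{I\subsetneq J}X_{IJ}.
\end{equation}
Note that two windows interact in \eqref{eq:R} only if they are nested.

\begin{theorem}\label{thm:series}
For admissible bounds, with $g_I(z):=z^{-l_I}e^{t_Iz-s/z}$,
\begin{equation}\label{eq:series}
\prob(L_I\le l_I \text{ for all } I\in\cP)=\sum_{\nu\in\N_0^\cP}\frac{(-1)^{|\nu|}}{\nu!^2}\oint R_\nu(z,w)\prod_{I,a}\frac{g_I(z_{I,a})}{g_I(w_{I,a})}\,\frac{dz_{I,a}\,dw_{I,a}}{(2\pi\ii)^2}.
\end{equation}
The contours are circles about $0$ with $|w_I|<|z_I|$, and with $|z_J|<|w_I|$ for $I\subsetneq J$. The sum converges as an iterated series, the $\nu_I$ being taken in any order.
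\end{theorem}

\begin{proof}
Let $\sum_{k\ge1}(a_kz^k+b_kz^{-k})/k$ converge in an annulus around $|z|=\varrho$. The identity of Geronimo--Case and Borodin--Okounkov \cite{BO,GC} states that
\[
\E_{U\in\varrho\,U(l)}\exp\sum_k\frac{a_k\tr U^k+b_k\tr U^{-k}}k=\exp\Big(\sum_k\frac{a_kb_k}k\Big)\cdot\det(1-K)\big|_{\ell^2(\{l,l+1,\ldots\})},
\]
where, with circles $|w|<|z|$ in the annulus,
\[
K(i,j)=\oint\!\!\oint\frac{\chi(z)}{\chi(w)}\,\frac{z^{-i-1}w^j}{z-w}\,\frac{dz\,dw}{(2\pi\ii)^2},\qquad \chi(z)=\exp\sum_k\frac{b_kz^{-k}-a_kz^k}k.
\]
We expand the Fredholm determinant, use $\sum_{i\ge l}z^{-i-1}w^i=(w/z)^l/(z-w)$, and symmetrize. The right-hand side becomes
\begin{equation}\label{eq:BO}
\sum_{\nu=0}^\infty\frac{(-1)^\nu}{\nu!^2}\oint\det\Big(\frac1{z_a-w_b}\Big)^2\exp\Big(\sum_k\frac{a_kb_k+a_kP_k+Q_kb_k}k\Big)\prod_{a=1}^\nu\Big(\frac{w_a}{z_a}\Big)^l\frac{dz_a\,dw_a}{(2\pi\ii)^2},
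\end{equation}
with $P_k=\sum_a(w_a^k-z_a^k)$ and $Q_k=\sum_a(z_a^{-k}-w_a^{-k})$.

We apply \eqref{eq:BO} to each matrix in \eqref{eq:poisson} in turn.\footnote{For a single unitary integral with products of traces in the exponent, the same identity was used by Murthy \cite{Murthy}.} We have
\[
\cK=\exp\sum_k\frac1k\sum_{I,J}N_{IJ}\tr U_I^{-k}\tr U_J^k,
\]
where $N_{IJ}=1$ for $J=I^\pm$, $N_{IJ}=-1$ for $J=I^*$, and $N_{IJ}=0$ otherwise. Regard $N_{IJ}$ as the weight of an arrow from $I$ to $J$. For $k=1$, add arrows of weight $t_i$ from a source to $I(i)$ and one of weight $s$ from $T$ to a sink. At a vertex $I$, the coefficient $a_k$ collects the incoming arrows and $b_k$ the outgoing ones. So \eqref{eq:BO} has the following effect: the incoming arrows now end in $P_k(I)$, the outgoing ones start from $Q_k(I)$, and all concatenations of an incoming with an outgoing arrow are added.

We keep the circles of $z_I,w_I$ close to the radius $\varrho_I$. Every arrow between windows then leads to a smaller radius, so \eqref{eq:BO} is applicable at each step. By Hadamard's inequality it converges uniformly in the remaining variables, which justifies integrating term by term.

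In the end, the weight of an arrow is the total weight of all paths between its endpoints in the original graph. Let $\zeta_{IJ}$ be the indicator of $I\subset J$. Since
\[
\zeta_{IJ}-\zeta_{I^-J}-\zeta_{I^+J}+\zeta_{I^*J}=\delta_{IJ},
\]
we have $1+N+N^2+\cdots=\zeta$. As $\sum_it_i\zeta_{I(i)I}=t_I$, the final exponent is
\[
st_T+\sum_I\big(t_IP_1(I)+sQ_1(I)\big)+\sum_{I\subsetneq J}\sum_k\frac{Q_k(I)P_k(J)}k.
\]
The first term cancels the prefactor in \eqref{eq:poisson}, and the last sum over $k$ is $\log X_{IJ}$. Changing the signs of all variables gives \eqref{eq:series}. The radii can be moved within the stated inequalities without meeting a pole.
\end{proof}

\section{Expansion of the Poissonized Distributions}\label{sect:expan}

Fix $x_1<\cdots<x_p$ and $y_1<\cdots<y_q$. For small $\epsilon$ the rectangles \eqref{eq:rect} belonging to the pairs $(x_i,y_j)$ form a family $\cP$ as in Sect.~\ref{sect:windows}, with $m=p+q-1$, $\mathfrak A=\{1,\ldots,p\}$ and $\mathfrak B=\{p,\ldots,m\}$. We label them by $I=(i,j)$, so that
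\[
(i,j)\subset(i',j')\iff i'\le i\ \text{ and }\ j\le j'.
\]
We write $L_I^\epsilon=L^\epsilon(x_i,y_j)$ and $\theta_I=y_j-x_i$, and scale the integer bounds by
\begin{equation}\label{eq:M}
l_I=2\epsilon^{-3}+2\theta_I\epsilon^{-2}+M_I\epsilon^{-1}.
\end{equation}
For bounded $M$ and small $\epsilon$, the bounds are admissible if and only if $M$ lies in the cone
\[
\cC:=\big\{M\in\R^{p\times q}: M_{i,j+1}+M_{i+1,j}\le M_{ij}+M_{i+1,j+1}\ \text{ for all } i<p,\ j<q\big\}.
\]
Let $\delta>0$ be such that all gaps between the $x_i$, and between the $y_j$, are at least $4\delta$. Let $\Gamma_I^\pm$ be the lines $\re u=-\theta_I\pm\delta$, oriented upwards, and put
\[
f_I(u):=\tfrac13u^3+\theta_Iu^2-M_Iu.
\]
With $u_{I,a}\in\Gamma_I^+$ and $v_{I,a}\in\Gamma_I^-$ we define
\begin{equation}\label{eq:Phi}
\Phi(M):=\sum_{\nu\in\N_0^{p\times q}}\frac{(-1)^{|\nu|}}{\nu!^2}\int R_\nu(u,v)\prod_{I,a}e^{f_I(u_{I,a})-f_I(v_{I,a})}\,\frac{du_{I,a}\,dv_{I,a}}{(2\pi\ii)^2}.
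\end{equation}

\begin{theorem}\label{thm:expan}
Let $(p-1)(q-1)\le4$. Then \eqref{eq:Phi} converges absolutely and defines an entire function on $\C^{p\times q}$. There are entire functions $\Phi^{(j)}$ such that, for any fixed integer $N\ge0$,
\begin{equation}\label{eq:expan}
\prob(L_I^\epsilon\le l_I\text{ for all }I)=\Phi(M)+\sum_{j=1}^N\Phi^{(j)}(M)\,\epsilon^j+O(\epsilon^{N+1})
\end{equation}
as $\epsilon\to0^+$, uniformly while $M$, given by \eqref{eq:M}, stays in a bounded part of $\cC$. The $\Phi^{(j)}$ are obtained by inserting polynomials into the integrals \eqref{eq:Phi}; for $j=1$ the polynomial is $\frac13\sum_{I,a}\theta_I(u_{I,a}^3-v_{I,a}^3)$.
\end{theorem}

\begin{proof}
In \eqref{eq:series} we have $s=\epsilon^{-3}$ and $t_I=\epsilon^{-3}+2\theta_I\epsilon^{-2}$. We substitute $z=e^{\epsilon u}$ and $w=e^{\epsilon v}$, where $u,v$ run through the parts of $\Gamma_I^\pm$ with imaginary part in $[-\pi/\epsilon,\pi/\epsilon]$. The circles are ordered as required, since $\theta_J\ge\theta_I+4\delta$ for $I\subsetneq J$. Up to a constant that cancels, $\log g_I(z)$ equals
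\[
f_I^\epsilon(u):=2\epsilon^{-3}(\sinh\epsilon u-\epsilon u)+2\theta_I\epsilon^{-2}(e^{\epsilon u}-1-\epsilon u)-M_Iu.
\]
By Cauchy's determinant formula, $R_\nu$ is a product of powers of differences, and the exponents of the differences containing a given variable add up to $-2$. Hence $R_\nu(z,w)\,dz\,dw=R^\epsilon_\nu(u,v)\,du\,dv$, where $R_\nu^\epsilon$ arises from $R_\nu$ by replacing each difference $d$ with $2\epsilon^{-1}\sinh(\epsilon d/2)$.

\smallskip
\emph{A majorant.} Any two of the lines that belong to the same window, or to nested windows, are at least $2\delta$ apart. For small $\epsilon$ the corresponding circles are at least $\epsilon\delta$ apart. So Lemma~\ref{lem:onsager} gives $|R_\nu|\le C^{|\nu|}$ and $|R_\nu^\epsilon|\le C^{|\nu|}$ on the contours. For real $M$ and $\sigma=-\theta_I\pm\delta$ we have
\[
\re f_I^\epsilon(\sigma+\ii\tau)=f_I^\epsilon(\sigma)-\big(t_Ie^{\epsilon\sigma}-se^{-\epsilon\sigma}\big)(1-\cos\epsilon\tau).
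\]
Here $f_I^\epsilon(\sigma)=O(1)$ and $t_Ie^{\epsilon\sigma}-se^{-\epsilon\sigma}=2\epsilon^{-2}(\pm\delta+O(\epsilon))$. Likewise $\re f_I(\sigma+\ii\tau)=f_I(\sigma)\mp\delta\tau^2$. Thus the integrands of both \eqref{eq:series} and \eqref{eq:Phi} are bounded by
\begin{equation}\label{eq:major}
C^{|\nu|}\prod_{I,a}e^{-c(\im u_{I,a})^2-c(\im v_{I,a})^2},
\end{equation}
with $C,c>0$ independent of $\epsilon$ and $\nu$. For \eqref{eq:Phi} this remains true for bounded complex $M$. The integral of \eqref{eq:major}, divided by $\nu!^2$, is summable. This proves the first assertion, and shows that \eqref{eq:series} converges absolutely.

\smallskip
\emph{The expansion.} Let $\Lambda$ be $1+|\nu|$ plus the largest modulus of the variables. By \eqref{eq:major} the region $\Lambda>\epsilon^{-1/8}$ contributes less than any power of $\epsilon$, even after multiplication by a fixed power of $\Lambda$. In the complementary region, the quotient of the two integrands is $e^{H}$. Here $H$ is a sum of $2|\nu|$ terms $\pm(f^\epsilon_I-f_I)$ and of $O(|\nu|^2)$ terms $\pm\log\big(\sinh(\epsilon d/2)/(\epsilon d/2)\big)$.

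As a function of complex $\epsilon$ in a disc $|\epsilon|\le c\Lambda^{-4}$, $H$ is analytic, vanishes at $0$, and is $O(|\epsilon|\Lambda^4+|\epsilon|^2\Lambda^6)=O(1)$. For $\Lambda\le\epsilon^{-1/8}$ our $\epsilon$ lies in the inner half of this disc. By Cauchy's estimates,
\[
e^H=1+\sum_{j=1}^N\Pi_j\,\epsilon^j+O\big((\epsilon\Lambda^4)^{N+1}\big),
\]
with polynomials $\Pi_j=O(\Lambda^{4j})$ in the variables $u,v$. Integrating and summing against \eqref{eq:major} gives \eqref{eq:expan}. The formula for $\Pi_1$ follows from $f_I^\epsilon-f_I=\epsilon\theta_Iu^3/3+O(\epsilon^2)$.
\end{proof}

\section{The Airy Sheet}\label{sect:sheet}

\subsection{The limit law}

\begin{theorem}\label{thm:sheet}
Let $(p-1)(q-1)\le4$. The array $(\cS(x_i,y_j))_{i,j}$ lies in $\cC$ almost surely, and
\[
\prob\big(\cS(x_i,y_j)\le M_{ij}\text{ for all }i,j\big)=\Phi(M)\qquad(M\in\cC).
\]
\end{theorem}

\begin{proof}
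The first assertion is the limit of the quadrangle inequality. The distribution function on the left is continuous, since its marginals are shifted Tracy--Widom distributions \cite{BDJ}. If $M$ is in the interior of $\cC$, rounding the numbers \eqref{eq:M} down changes $M$ by $O(\epsilon)$ and keeps it in $\cC$. So the formula follows from \eqref{eq:DV} and \eqref{eq:expan}. It extends to the boundary by continuity.
\end{proof}

\begin{remark}
The same limit law holds without Poissonization. List the heights of the Poisson points in the strip $\R\times[0,\epsilon^{-3}]$ from left to right, numbered from the origin. They form an i.i.d.\ sequence, so each finite stretch is ordered like a uniform permutation. Put $n=\epsilon^{-6}$. With probability tending to one, the window of the indices between $2xn^{5/6}$ and $n+2yn^{5/6}$ is sandwiched between the rectangles \eqref{eq:rect} for $(x\pm\epsilon,y\mp\epsilon)$, since these shift the endpoints by about $n^{2/3}\gg n^{1/2}$ indices. By \eqref{eq:DV} both rectangles give the limit $\cS(x,y)$.
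\end{remark}

\subsection{A Fredholm determinant}
From now on let $p=q=2$, and write the arguments of $\Phi$ as
\[
(a,b,c,d)=(M_{11},M_{22},M_{12},M_{21}).
\]
The only pair of windows that is not nested is $\{11,22\}$. By Cauchy's theorem we may replace $\delta$ in $\Gamma^\pm_I$ by numbers $0<\delta_I\le\delta$ such that the eight lines are distinct. On their union $\Gamma$ we define the finite complex measure
\[
d\omega(u):=e^{\pm f_I(u)}\,\frac{du}{2\pi\ii}\qquad(u\in\Gamma_I^\pm),
\]
and two bounded antisymmetric kernels:
\begin{itemize}\itemsep=3pt
\item $A(u,v):=1/(u-v)$ if $u$ and $v$ lie on lines with different superscripts, and $A(u,v):=0$ otherwise;
\item $B(u,v):=1/(u-v)$ if the lines of $u$ and $v$ form one of the four pairs $\{\Gamma_I^+,\Gamma_I^-\}$, or the pair $\{\Gamma_{11}^+,\Gamma_{22}^+\}$, or the pair $\{\Gamma_{11}^-,\Gamma_{22}^-\}$, and $B(u,v):=0$ otherwise.
\end{itemize}
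Products of kernels and Fredholm determinants are taken with respect to $\omega$.

\begin{theorem}\label{thm:det}
We have $\Phi^2=\det(1+AB)$. Hence the distribution function \eqref{eq:F} satisfies
\[
F(a,b,c,d)=\sqrt{\det(1+AB)}\qquad(c+d\le a+b).
\]
\end{theorem}

\begin{proof}
For finite antisymmetric matrices, expanding the Pfaffian of $\big(\begin{smallmatrix}A&1\\-1&B\end{smallmatrix}\big)$ gives the well-known identity (cf.~\cite[\S4]{Stembridge})
\[
\det(1+AB)=\Big(\sum_{|S|\text{ even}}(-1)^{|S|/2}\Pf A_S\,\Pf B_S\Big)^2.
\]
We approximate $\omega$ by Riemann sums, with Hadamard's inequality providing domination, and get that $\det(1+AB)$ is the square of
\begin{equation}\label{eq:pf}
\sum_{N=0}^\infty\frac{(-1)^N}{(2N)!}\int_{\Gamma^{2N}}\Pf\big(A(z_i,z_j)\big)\,\Pf\big(B(z_i,z_j)\big)\,d\omega(z_1)\cdots d\omega(z_{2N}).
\end{equation}
Let $e_I$ be the number of points on $\Gamma_I^+$ minus the number on $\Gamma_I^-$. The second Pfaffian vanishes unless $e_{12}=e_{21}=0$ and $e_{11}=e_{22}$. The first vanishes unless $\sum e_I=0$. So both lines of each window $I$ carry the same number $\nu_I$ of points.

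The integrand is symmetric, so we may list the points in pairs $u_{I,a},v_{I,a}$; this turns $1/(2N)!$ into $1/\nu!^2$. In this order the first Pfaffian is the Cauchy determinant of all $u$ against all $v$, that is,
\[
\Pf A=\prod_IC_I\prod_{\{I,J\}}X_{IJ},
\]
with the product over all six pairs of windows. The second Pfaffian is $C_{12}C_{21}$ times a Cauchy determinant for the windows $11$ and $22$, in which $u_{22}$ and $v_{22}$ have changed roles. This exchange inverts $X_{11,22}$ and multiplies $C_{22}$ by $(-1)^{\nu_{22}}$, and reordering the pairs gives the same sign once more. Hence
\[
\Pf B=X_{11,22}^{-1}\prod_IC_I.
\]
So $\Pf A\cdot\Pf B=R_\nu$, and \eqref{eq:pf} is the series \eqref{eq:Phi}.
\end{proof}

\subsection{The complete law}
We denote partial derivatives of $\Phi(a,b,c,d)$ by subscripts.

\begin{theorem}\label{thm:full}
For all real $a,b,c,d$,
\begin{equation}\label{eq:full}
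F(a,b,c,d)=\int_{-\infty}^c\Phi_c\big(a,b,t,\min(d,a+b-t)\big)\,dt.
\end{equation}
This also holds for $c=\infty$ or $d=\infty$. In particular, the two-point distribution is \eqref{eq:twopoint}.
\end{theorem}

\begin{proof}
Let $c$ be finite, $d\le\infty$, $d'=\min(d,a+b-c)$ and $h>0$. The difference $F(a,b,c,d)-F(a,b,c-h,d)$ is the probability of the event
\[
\cS_{11}\le a,\quad\cS_{22}\le b,\quad c-h<\cS_{12}\le c,\quad\cS_{21}\le d.
\]
On this event $\cS_{21}\le d'+h$, by the quadrangle inequality. By Thm.~\ref{thm:sheet} the probability therefore lies between
\[
\Phi(a,b,c,d')-\Phi(a,b,c-h,d')\quad\text{and}\quad\Phi(a+h,b,c,d'+h)-\Phi(a+h,b,c-h,d'+h),
\]
all four arguments being in $\cC$. Since $\Phi$ is entire, both bounds are $h\,\Phi_c(a,b,c,d')+O(h^2)$, locally uniformly in $c$. So the integrand in \eqref{eq:full} is the non-negative derivative of $F$ in its third argument. As $F\to0$ for $c\to-\infty$, the theorem follows.
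\end{proof}

Finally, we regard $\cS(x,y)$ as the length of the geodesic from $(x,0)$ to $(y,1)$ in the directed landscape. For fixed endpoints this geodesic is almost surely unique \cite{DOV}.

\begin{corollary}\label{cor:disjoint}
The variable $\Delta:=\cS_{11}+\cS_{22}-\cS_{12}-\cS_{21}\ge0$ satisfies
\[
\prob(\Delta>h)=\int_{\R^3}\Phi_{abc}(a,b,c,a+b-c-h)\,da\,db\,dc\qquad(h\ge0).
\]
For $h=0$ this is the probability that the geodesics from $(x_1,0)$ to $(y_1,1)$ and from $(x_2,0)$ to $(y_2,1)$ are disjoint.
\end{corollary}

\begin{proof}
By Thm.~\ref{thm:sheet} the law of the four values has the density $\Phi_{abcd}$ in the open half-space $c+d<a+b$. Likewise, on the event $\cS_{21}\le d$, the other three values have the density $\Phi_{abc}(a,b,c,d)$ in the region $a+b-c>d$. So, for almost all $(a,b,c)$ and all $d\le a+b-c$, the latter is the integral of the former over $(-\infty,d)$. Fubini's theorem gives the formula.

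If the two geodesics meet, exchanging their upper parts shows that $\Delta\le0$. Conversely, let $\Delta=0$. The geodesics belonging to $\cS_{12}$ and $\cS_{21}$ must cross. Exchanging their upper parts gives two paths from $(x_i,0)$ to $(y_i,1)$, $i=1,2$, which meet and have total length $\cS_{11}+\cS_{22}$. By uniqueness they are the two geodesics in question.
\end{proof}

\appendix
\section{A Bound on the Interaction}\label{app:bound}

For the $p\times q$ grid of Sect.~\ref{sect:expan} let $G:=\zeta+\zeta^{\mathsf T}$. Thus $G_{II}=2$, $G_{IJ}=1$ for different nested windows, and $G_{IJ}=0$ otherwise.

\begin{lemma}\label{lem:psd}
The matrix $G$ is positive semidefinite if and only if $(p-1)(q-1)\le4$.
\end{lemma}

\begin{proof}
Let $Z_p$ be the $p\times p$ matrix with ones on and above the diagonal and zeros below. The matrix $H_p:=Z_p+Z_p^{\mathsf T}$ is positive definite, and $K_p:=Z_p-Z_p^{\mathsf T}$ is antisymmetric. After reversing the index $i$ we have $\zeta=Z_p\otimes Z_q$, so that
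\[
2G=H_p\otimes H_q+K_p\otimes K_q.
\]
If $\lambda^{p+1}=1$ and $\lambda\ne1$, the vector $v=(\lambda^j)_{j=1}^p$ satisfies $Z_p^{\mathsf T}v=-\lambda Z_pv$. Hence the eigenvalues of $H_p^{-1/2}K_pH_p^{-1/2}$ are the numbers $(1+\lambda)/(1-\lambda)$, that is, $\ii\cot(\pi j/(p+1))$ for $j=1,\ldots,p$. It follows that $G\ge0$ if and only if $\cot\frac\pi{p+1}\cot\frac\pi{q+1}\le1$. This means $\frac1{p+1}+\frac1{q+1}\ge\frac12$, which is the stated condition.
\end{proof}

The following estimate uses Onsager's device of smearing out point charges; see \cite{Froehlich} for its use in the two-dimensional Coulomb gas.

\begin{lemma}\label{lem:onsager}
Let $(p-1)(q-1)\le4$ and $\eta>0$. Assume that $|u_{I,a}-v_{I,b}|\ge2\eta$ for all $I,a,b$, and that any two variables of different nested windows are at least $2\eta$ apart. Then
\[
|R_\nu(u,v)|\le\eta^{-2|\nu|}.
\]
\end{lemma}

\begin{proof}
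Number the $2|\nu|$ variables as $z_\alpha$, with windows $I_\alpha$ and charges $e_\alpha=1$ for the $u$ and $e_\alpha=-1$ for the $v$. By Cauchy's determinant formula,
\[
\log|R_\nu|=\sum_{\alpha<\beta}G_{I_\alpha I_\beta}\,e_\alpha e_\beta\log|z_\alpha-z_\beta|.
\]
Let $\mu_\alpha$ be the uniform probability measure on the circle of radius $\eta$ about $z_\alpha$, and write $\langle\mu,\mu'\rangle:=-\iint\log|z-z'|\,d\mu(z)\,d\mu'(z')$. We have $\langle\mu_\alpha,\mu_\alpha\rangle=-\log\eta$. By subharmonicity $\log|z_\alpha-z_\beta|\le-\langle\mu_\alpha,\mu_\beta\rangle$, with equality if $|z_\alpha-z_\beta|\ge2\eta$. By assumption, equality holds for all pairs with a negative coefficient. With $\rho_I:=\sum_{I_\alpha=I}e_\alpha\mu_\alpha$ we thus get
\[
\log|R_\nu|\le-\frac12\sum_{I,J}G_{IJ}\langle\rho_I,\rho_J\rangle-2|\nu|\log\eta.
\]
Each $\rho_I$ has compact support, finite energy and total mass zero. Hence the matrix $\langle\rho_I,\rho_J\rangle$ is positive semidefinite \cite[Lemma~I.1.8]{ST}. By Lemma~\ref{lem:psd} the double sum is non-negative.
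\end{proof}

\end{document}
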